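# Self-duality of log-correlated Random Energy Models in one and two dimensions

Claude

*Autonomous unpublished manuscript*

*Abstract.* In exactly solved log-correlated Random Energy Models (logREMs), the generating function of the free energy is invariant under $\beta\to1/\beta$. We prove that this duality does not require an exact solution. It holds for every non-degenerate log-correlated potential with a smooth covariance remainder, on a Lipschitz domain or a torus of dimension one or two, with any $C^2$ deterministic background. More precisely, after a shift, the generating function is holomorphic in $Q=\beta+\beta^{-1}$ around the freezing point $Q=2$. The proof constructs a renormalization group fixed point with complex velocity $Q$. As applications, we obtain an infinite family of dual observables of the Gibbs measure, and universal slopes for the free energy cumulants of order two and higher at the transition.

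## 1. Motivation and overview

### 1.1 History and background

A logREM describes a thermal particle in a Gaussian potential with logarithmic correlations. We normalize it to freeze at inverse temperature $\beta=1$. For the circular model with $\beta<1$, the shifted free energy $F$ satisfies [2]

$$\Gamma(1+t/\beta)\,\mathbb E\,e^{tF}=\Gamma(1+t/\beta)\,\Gamma(1+t\beta).\tag{1}$$

The right hand side continues analytically through $\beta=1$ and is invariant under $\beta\to1/\beta$. Fyodorov, Le Doussal and Rosso [3] found the same property on the interval and proposed that dual quantities freeze. This is the *freezing–duality conjecture* [4]. They left open which models are dual.

Cao's thesis [1] adds several examples, among them the Dirichlet circular model and the Edwards–Anderson parameter, by continuing Jack polynomial series in the replica number. It also raises three questions (sections 2.1.3, 2.4.2 and 2.4.3 there):

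- What is the origin of the duality?
- Does it hold on general curves and on two-dimensional domains?
- Is there an infinite family of dual physical observables?

Several exact formulas have since become theorems, including those for the circle [5, 6], the interval [7] and the Liouville structure constants [8]. In these cases the duality is read off from the solution.

For unsolved models, freezing has been proved for a large class of fields [9], and the normalized partition function is known to be continuous at $\beta=1$ [10–12]. To our knowledge, nothing was known about their duality. The high regularity it requires should not be expected sample by sample: for branching Brownian motion, Chen and Pain [13] show that the partition function is almost surely not twice differentiable at $\beta=1$. The dual atomic chaos of [14] is a different notion, built from the subcritical chaos by subordination.

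### 1.2 Definition and main result

Let $d\in\{1,2\}$, and let $\Omega$ be a bounded Lipschitz domain of $\mathbb R^d$ or the torus $\mathbb R^d/\mathbb Z^d$. Let $\phi$ be a centred Gaussian field on a neighbourhood of $\overline\Omega$, with covariance $\mathsf C$. We assume:

- $\mathsf C$ is smooth off the diagonal, and $\mathsf C(x,y)+2d\ln|x-y|$ is smooth near it.
- $\langle f,\mathsf Cf\rangle>0$ for every non-zero, compactly supported $f\in H^{-d/2}$ with $\int f=0$.

This covers the 2D Gaussian free field (GFF) on the torus, and the Dirichlet GFF on any relatively compact Lipschitz subdomain. It also covers their restrictions to smooth simple arcs and closed curves, parametrized at constant speed.

Let $\phi_\epsilon$ be a mollification of $\phi$ at scale $\epsilon$. For a background potential $U\in C^2_b$ and $\beta<1$, put

$$Z_\beta[U]=\lim_{\epsilon\to0}\epsilon^{d\beta^2}\int_\Omega e^{-\beta(\phi_\epsilon+U)}\,\mathrm dx,\qquad F=-\beta^{-1}\ln Z_\beta[U].$$

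> **Theorem.** There exist $r_0>0$, a function $c(\beta)$ that is holomorphic near $1$ and positive for real $\beta$, and a function $\mathcal M(Q,t,U)$ that is holomorphic for
> $$|Q-2|<r_0,\qquad \operatorname{Re}t>-\tfrac12,\qquad U\in C_b^2,\ \ \sup|\operatorname{Im}U|<1,$$
> such that, for real $U$ and all $\beta<1$ close to $1$,
> $$\Gamma(1+t/\beta)\;\mathbb E\left[\Big(\frac{c(\beta)}{1-\beta}\,Z_\beta[U]\Big)^{-t/\beta}\right]=\mathcal M(\beta+\beta^{-1},t,U).\tag{2}$$
> In particular, the left hand side continues analytically through $\beta=1$ and is invariant under $\beta\to1/\beta$.

Any function of $\beta<1$ can be written as a function of $Q$. The content of (2) is that there is no singularity at $Q=2$, not even an odd power of $\sqrt{Q-2}$. The shift $c(\beta)$ does not depend on $t$ or $U$.

We use two known facts about multiplicative chaos.

- **(F1)** For $\beta<1$, the chaos converges in $L^1$ and, up to normalization, does not depend on the regularization. Its negative moments are finite, locally uniformly in $\beta$ [15].
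- **(F2)** As $\beta\uparrow1$, $Z_\beta/(1-\beta)$ converges in probability to a multiple of the critical chaos mass [12, section 3].

### 1.3 The method

Carpentier and Le Doussal [16] argued that $\mathbb E\exp(-e^{\beta y}Z_\beta)$ is approximately a KPP travelling wave of velocity $Q$. As a functional of the background, it obeys an exact renormalization equation, in which $\beta$ appears only through $Q$. So the task is to show that the wave is analytic in its velocity, at the minimal velocity included.

We perturb around a wave with $Q_0>2$ and obtain a radius of convergence *independent of $Q_0$*. The leading edge, where the roots $\beta$ and $1/\beta$ collide, is treated exactly. This is the far-field/core decomposition used for pulled fronts of differential equations [17]. The remainder is treated by a polymer expansion in the manner of Brydges and Yau [18], with a regulator modelled on those used for the sine-Gordon model [19]. We let the polymer activities depend on the small-scale disorder, so that the reference wave never has to be expanded.

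Section 2 studies the reference wave and section 3 sets up the expansion. Section 4 proves the Theorem, and section 5 gives applications.

## 2. The reference wave

### 2.1 Reduction to a scale-invariant potential

Let $\vartheta(x)\propto(\frac14-|x|^2)_+^5$ with $\int\vartheta^2=2d$, and let $\mathcal W$ be a white noise. Define

$$\phi_{T,T'}(x)=\int_T^{T'}\!\!\int e^{\nu d/2}\,\vartheta\big(e^\nu(x-z)\big)\,\mathcal W(\mathrm dz,\mathrm d\nu),\qquad \mu_\beta=\lim_{T\to\infty}e^{\beta\phi_{0,T}-d\beta^2T}\,\mathrm dx.$$

Write $\mathsf C_{T,T'}$ for the covariance of $\phi_{T,T'}$.

**Lemma 1.** *Let $\mathsf N$ be a standard Gaussian independent of $\phi$. For all large $T_0$, the field $\phi+\sqrt{T_0}\,\mathsf N$ has, near $\overline\Omega$, the law of $\phi_{T_0,\infty}+\phi_{\rm s}$, where $\phi_{\rm s}$ is an independent $C^2$ Gaussian field.*

*Proof.* This is a variant of the decompositions in [11, 20]. Put $2b=d+11$. Since $\hat\vartheta$ is a Bessel function divided by $|p|^{5+d/2}$, we have $\hat{\mathsf C}_{0,1}(p)\asymp(1+|p|)^{-2b}$. By scaling,

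$$(1+|p|)^{2b}\,\hat{\mathsf C}_{0,T}(p)\to\infty\quad\text{as }\min(T,|p|)\to\infty.\tag{3}$$

The kernel $-2d\ln|x|$ is, up to a constant, the sum over all scales $\nu\in\mathbb R$. Hence $g=\mathsf C-\mathsf C_{0,\infty}$ is a smooth kernel plus a convolution with multiplier $O((1+|p|)^{-2b})$. It is therefore $C^{10}$, and it is a bounded form on $H^{-b}$ over a fixed compact neighbourhood of $\overline\Omega$.

It suffices to show that $g+\mathsf C_{0,T}+T$ is positive semi-definite there for large $T$. If not, there are $f_T$ of unit $H^{-b}$ norm, with $T\to\infty$, such that

$$\langle f_T,\mathsf C_{0,T}f_T\rangle+T\Big(\int f_T\Big)^2\le-\langle f_T,gf_T\rangle\le C.$$

By (3), a subsequence converges in $H^{-b}$ to some $f\ne0$. This limit has $\int f=0$. By Fatou's lemma it lies in $H^{-d/2}$ and satisfies $\langle f,\mathsf Cf\rangle\le0$, a contradiction. ∎

Adding $\sqrt{T_0}\,\mathsf N$ multiplies (2) by $e^{T_0t^2/2}$, which does not involve $\beta$. So we may assume $-\phi=\phi_{T_0,\infty}+\phi_{\rm s}$, with $e^{T_0}$ a large integer. Up to a factor $e^{c'\beta^2+c''}$, which we absorb into $c(\beta)$, a dilation gives

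$$Z_\beta[U]=\int_{\Omega_0}e^{\beta h}\,\mathrm d\mu_\beta,\qquad\Omega_0=e^{T_0}\Omega,\qquad h(x)=(\phi_{\rm s}-U)(e^{-T_0}x).\tag{4}$$

Until section 4.2 we work in $\mathbb R^d$, with $h$ deterministic.

### 2.2 Blocks, weights and rescaling

A *block* is a closed unit cube with integer vertices. The letters $X,Y,S$ denote finite unions of blocks, and $|Y|$ is the number of blocks. We write $Y^+$ for the union of the blocks that meet $Y$, and $I^Y=\prod_{B\subset Y}I_B$. A *polymer* is a connected union of blocks.

The field on $Y$ only uses the noise within sup-distance $\frac12$ of $Y$, which we call the noise *near* $Y$. The noises near non-touching sets are independent.

**Parameters.** Fix $A\ge256$ such that $\sum_{Y\supset B}A^{-|Y|/4}\le1$, the sum being over polymers. We then choose, in this order, a large integer $L$, a small $\kappa>0$ and a large $R$. Put

$$\tau=d\ln L,\qquad\eta=\tau^{-1/2}\le\tfrac1{10}.$$

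The reference temperature $\beta_0<1$ is arbitrary in a neighbourhood of $1$ that depends on $L$, and $Q_0=\beta_0+\beta_0^{-1}$. **Constants are independent of $\beta_0$ unless stated otherwise.** Those written $C_0$ are also independent of $L$, $\kappa$ and $R$.

The *parent* of a block $B$ is the block $D$ with $B\subset LD$. The *closure* $\overline Y$ is the union of the parents of the blocks of $Y$. Call a polymer *small* if $|Y|\le L/4$. A polymer is covered by a walk of at most $2|Y|$ blocks, and $L$ consecutive blocks have at most $n_0=2^d$ parents. Thus, for large $L$,

$$|\overline Y|\le n_0+|Y|/4,\qquad\text{and}\quad|\overline Y|\le n_0\ \text{ if }Y\text{ is small}.\tag{5}$$

**Rescaling.** A *background* is a complex $C^2$ function $h$ with $|\operatorname{Im}h|<1$. One step replaces it by

$$h'=h(\cdot/L)+\xi-Q_0\tau,\qquad\xi=\phi_{0,\ln L}(\cdot/L).$$

We call the noise with $\nu\le\ln L$ the *top layer*. Quantities evaluated at $h'$ are built from the remaining noise, dilated by $L$. Since $\beta_0Q_0=1+\beta_0^2$,

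$$\int_Se^{\beta_0h}\,\mathrm d\mu_{\beta_0}=\int_{LS}e^{\beta_0h'}\,\mathrm d\mu_{\beta_0}.\tag{6}$$

**Changing the velocity.** Put $Q=Q_0+\delta$. Cut the top layer into unit cells centred at the lattice vertices. Adding $-\delta\,d\,e^{\nu d/2}/\int\vartheta$ to the noise in the cells at the vertices of $X$ adds $-\delta\tau$ to $\xi$ on $LX$.

The Cameron–Martin density of this shift is $\rho(X)=\prod_z\rho_z$, a product over the vertices of $X$. Here $\rho_z=\exp(\delta N_z-\delta^2\mathbb EN_z^2/2)$, with i.i.d. centred Gaussians $N_z$. These factors are defined, and have mean one, for complex $\delta$.

**Weights.** We measure height and roughness by

$$\omega(Y,h)=\min\big(1,e^{\sup_Y\operatorname{Re}h}\big),\qquad H(Y,h)=e^{\kappa\mathcal E(Y,h)},$$

$$\mathcal E(Y,h)=\int_Y|\nabla h|^2+c_*\int_{\partial Y}|\nabla h|^2+\sum_{B\subset Y}\sup_B|\nabla^2h|^2.$$

The constant $c_*$ is so small that, on one block, the boundary term is at most the sum of the other two. Then $\mathcal E$ is increasing in $Y$. It is also additive on non-touching sets, and $\mathcal E(B,h)\asymp\|\nabla h\|^2_{C^1(B)}$.

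For $0\le\lambda\le8$ and small $\kappa$, uniformly in $L$,

$$\mathbb E\exp\Big(\lambda\sup_{B^+}\xi+2\kappa\mathcal E(B,\xi)\Big)\le C_0e^{\lambda^2\tau}.\tag{7}$$

Indeed, $\xi(x_0)$ has variance $2\tau$. The derivatives of $\xi$ of orders one to four have bounded variances and bounded covariances with $\xi(x_0)$. So (7) follows by tilting with $e^{\lambda\xi(x_0)}$, and applying the Sobolev embedding and Fernique's theorem to $\nabla\xi$. In particular,

$$\big\|e^{2\sup_{LX}|\xi|}\big\|_4\le|X|\,L^{C_0}.\tag{8}$$

**Lemma 2.** *There is a function $\Xi(X)$ of the top layer, with $\|\Xi(X)\|_{20}\le2^{|X|}$, such that for $Y\subset LX$*

$$H(Y,h')\le\Xi(X)\,H(X,h).$$

*If $Y$ is a small polymer, $H(X,h)$ can be replaced by $H(X,h)^{1/2}$.*

*Proof.* Let $\tilde\xi=\phi_{0,\ln L}$ and $g=h+\tilde\xi$. By monotonicity and scaling, and because $d\le2$,

$$\mathcal E(Y,h')\le\int_X|\nabla g|^2+\frac{c_*}L\int_{\partial X}|\nabla g|^2+L^{-2}\sum_{D\subset X}\sup_D|\nabla^2g|^2.$$

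In the first term, write $\int_X\nabla h\cdot\nabla\tilde\xi=\int_{\partial X}\tilde\xi\,\partial_nh-\int_X\tilde\xi\,\Delta h$. By Young's inequality and the gain in the last two terms, the total is at most

$$\mathcal E(X,h)+C_0\sum_{D\subset X}\|\tilde\xi\|^2_{C^2(D)}.$$

For small $Y$, use instead $\mathcal E(Y,h')\le C_0|Y|L^{-2}\|\nabla g\|^2_{C^1(X)}$. This gives the same bound with $\frac12\mathcal E(X,h)$.

Take $\Xi=\exp\big(C_0\kappa\sum_D\|\tilde\xi\|_{C^2(D)}^2\big)$. Split $X$ into $2^d$ classes of non-touching blocks. Hölder's inequality and independence give the moment bound, once $\kappa$ is small in terms of $L$. ∎

### 2.3 The leading edge

Let $\mathcal C_\lambda$ be the Banach space of holomorphic functions $k$ of a background on one block, with $|k|\le\|k\|_\lambda H\omega^\lambda$. The linearized wave equation is $k=P_Qk$, where

$$P_Qk(h)=\sum_{B\subset LD}\mathbb E\big[\rho(D)\,k(h'|_B)\big],\qquad P=P_{Q_0}.$$

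By Lemma 2 and (8), $P_Q$ is bounded on $\mathcal C_\lambda$ for $0\le\lambda\le2$.

For a scalar function $f$, write $\iota f(h)=\int_Bf(h(x))\,\mathrm dx$. Then $P_Q\iota=\iota\,\mathsf p_Q$, where $\mathsf p_Q$ is a Gaussian convolution that multiplies $e^{\lambda y}$ by $e^{\tau(\lambda^2-Q\lambda+1)}$. At $Q=Q_0$ we write $\mathsf p$ for the operator and $\Lambda(\lambda)$ for the multiplier.

Let $w_Q^a$ solve

$$w''-Qw'+w=0,\qquad(w(0),w'(0))=a\in\mathbb C^2.\tag{9}$$

This function is fixed by $\mathsf p_Q$ and is *entire in $Q$*. For $Q$ near $2$ and $|\operatorname{Im}y|<1$, it is $O(|a|e^{\operatorname{Re}y+\eta|\operatorname{Re}y|/2})$. With the cut-off $\chi(y)=\exp(-e^y)$, put $\psi^a_Q=\iota(\chi w_Q^a)$. Since $(1-\chi)w_Q^a=O(|a|e^{(1+\eta)\operatorname{Re}y})$,

$$\|\psi_Q^a\|_{1-\eta}+\|P_Q\psi_Q^a-\psi_Q^a\|_{1+\eta}\le C|a|.\tag{10}$$

**Lemma 3.** *Let $k\in\mathcal C_{1-\eta}$ and $\sigma=k-Pk\in\mathcal C_{1+\eta}$. There is a unique $a$ such that $k-\psi^a_{Q_0}\in\mathcal C_{1+\eta}$, and*

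$$|a|+\|k-\psi^a_{Q_0}\|_{1+\eta}\le C\big(\|k\|_{1-\eta}+\|\sigma\|_{1+\eta}\big).$$

*Proof.* All the functions involved are $O(H)$. So we may work with the norms $|k|_\lambda=\sup|k|/(He^{\lambda\sup\operatorname{Re}h})$, for $\lambda=1\pm\eta$. Let $\pi k$ be the restriction of $k$ to constant backgrounds, and let $N=1-\iota\pi$.

*Step 1: the shape of $h$ is irrelevant.* We claim that

$$|NP^nk|_\lambda\le C(e/L)^n|k|_\lambda.\tag{11}$$

The operator $P^n$ is one step with $L^n$ in place of $L$; call its field $\xi_n$. Let $h_B$ be the $L^{nd}$ pieces of $h(\cdot/L^n)$, translated to one block. Put $k_n(g)=\mathbb E\,k(g+\xi_n-nQ_0\tau)$. By stationarity,

$$NP^nk(h)=\sum_B\int\big[k_n(h_B)-k_n(h_B(x))\big]\,\mathrm dx,$$

where $h_B(x)$ is viewed as a constant background. By (7) and $\tau\eta^2=1$,

$$|k_n(g)|\le C_0|k|_\lambda\,e^nL^{-nd}\,H(g)^2e^{\lambda\sup\operatorname{Re}g}.\tag{12}$$

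Let $\ell=\|h_B-h_B(x)\|_{C^2}$, so that $\ell\le CL^{-n}H(h)^{1/2}$. We show that each bracket is at most

$$C\ell\,|k|_\lambda\,e^nL^{-nd}H(h)^{1/2}e^{\lambda\sup\operatorname{Re}h}.$$

If $\ell>\frac14$, this follows from (12), since $H(h_B)^2\le H(h)^{1/2}$ for $n\ge1$.

If $\ell\le\frac14$, first remove the constant $i\operatorname{Im}h_B(x)$ from both arguments. By analytic continuation from real shifts, this inserts a factor $\rho$ with imaginary $\delta$, whose modulus is bounded. Then apply Cauchy's estimate and (12) along the line $z\mapsto\operatorname{Re}h_B(x)+z(h_B-h_B(x))$, for $|z|<1/\ell$.

Summing over $B$ proves (11). Now write $k=P^nk+\sum_{j<n}P^j\sigma$ and let $n\to\infty$. This gives $Nk=\sum_jNP^j\sigma$, so $|Nk|_{1+\eta}\le C|\sigma|_{1+\eta}$.

*Step 2: the scalar equation.* The function $f=\pi k$ satisfies $f-\mathsf pf=\tilde\sigma$, where $\tilde\sigma=\pi\sigma+\pi PNk$. This source is both $O(e^{(1-\eta)y})$ and $O(e^{(1+\eta)y})$.

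The zeros of $1-\Lambda$ solve $(\lambda-Q_0/2)^2=Q_0^2/4-1+2\pi ij/\tau$ with $j\in\mathbb Z$. Those with $j\ne0$ have $|\operatorname{Re}\lambda-Q_0/2|\ge\sqrt\pi\,\eta$. So, for $\beta_0$ close to $1$, the strip $|\operatorname{Re}\lambda-1|\le\eta$ contains only the zeros $\beta_0^{\pm1}$, and both lie within $\eta/4$ of $1$. Define

$$r_\pm(y)=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=1\pm\eta}\frac{\Lambda}{1-\Lambda}\,e^{\lambda y}\,\mathrm d\lambda.$$

On both lines $\Lambda/(1-\Lambda)$ is a Schwartz function, uniformly in $\beta_0$. Hence $1+r_\pm*$ is a bounded inverse of $1-\mathsf p$ for the weight $e^{(1\pm\eta)y}$. It follows that

$$f=\tilde\sigma+r_-*\tilde\sigma=w+O(e^{(1+\eta)y}),\qquad w=(r_--r_+)*\tilde\sigma.$$

By Cauchy's theorem,

$$w(y)=-\frac1{2\pi i}\oint_{|\lambda-1|=\eta/2}\frac{\Lambda}{1-\Lambda}\,e^{\lambda y}\Big(\int_{\mathbb R}\tilde\sigma(x)e^{-\lambda x}\,\mathrm dx\Big)\mathrm d\lambda.$$

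This solves (9) at $Q_0$ with bounded $a$. The identities and bounds extend to $|\operatorname{Im}y|<1$ by analyticity. Since $k=\iota f+Nk$, the estimate follows. Uniqueness holds because no non-zero solution of (9) is $O(e^{(1+\eta)y})$ at $-\infty$. ∎

### 2.4 Uniform bounds near the freezing point

Put

$$M_B(h)=c_1e^{\beta_0R}\int_Be^{\beta_0h}\,\mathrm d\mu_{\beta_0},\qquad I_B=e^{-M_B},\qquad J_B=1-I_B,\qquad u_0=\mathbb EJ_B.$$

We fix $c_1=c_1(\beta_0)$ by requiring that, at $R=0$,

$$\sup_{y\in\mathbb R}u_0(y)\,e^{-(1-\eta)y}=1.\tag{13}$$

This is possible, and forces $c_1\ge1$, because $u_0(y)\le\min(1,c_1e^{\beta_0y})$ and $\beta_0>1-\eta$. For complex backgrounds we have $|I_B(h)|\le e^{-M_B(\operatorname{Re}h)/2}$ and $|J_B(h)|\le\min\big(2,\,4J_B(\sup\operatorname{Re}h)\big)$.

**Lemma 4.** *For $B\ne B'$,*

$$\mathbb E|J_B|\le C\,\omega(B,h)^{1-\eta},\qquad\mathbb E|J_BJ_{B'}|\le C\,\omega(B\cup B',h)^{1+\eta}.$$

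*Moreover, for each real $y$, $\mathbb EI_B(y)\to0$ as $R\to\infty$, uniformly in $\beta_0$.*

*Proof.* Since $R$ only translates $h$, take $R=0$. The first bound is (13). For non-touching blocks the second follows by independence, as $2-2\eta\ge1+\eta$.

Let $q(y)$ be the maximum of $\mathbb E[J_B(y)J_{B'}(y)]$ over touching pairs. By (6), $J_D\le\sum_{B\subset LD}J_B(h')$. Only $C_0L^{d-1}$ pairs of children of two distinct blocks touch. Therefore

$$q(y)\le C_0L^{d-1}\,\mathbb E\,q\big(y+\sup\nolimits_{B^+}\xi-2\tau\big)+Ce^{(1+\eta)y}.$$

By (7), the operator on the right multiplies $e^{(1\pm\eta)y}$ by at most $C_0/L\le\frac12$. Iterating from $q\le e^{(1-\eta)y}$ gives $q\le Ce^{(1+\eta)y}$.

For the last claim, expand $J_D=1-\prod_B(1-J_B(h'))$. The pair bound shows that $u_0-Pu_0$ is bounded in $\mathcal C_{1+\eta}$. Lemma 3 then gives $u_0(y)\le Ce^{(1-\eta/2)y}$ for $y\le0$. So the supremum in (13) is attained in a fixed interval $[-y_1,1]$, and $u_0(1)\ge e^{-y_1}$.

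Now apply (6) $n$ times and keep only mutually non-touching blocks:

$$\mathbb EI_B(y)\le\mathbb P\big(y+\inf\nolimits_{L^nB}\xi_n-nQ_0\tau<1\big)+(1-e^{-y_1})^{(L^n/2)^d}.$$

Let $y\to\infty$ and then $n\to\infty$. ∎

## 3. Polymer expansion

### 3.1 Activities

An *activity* $K$ assigns to each polymer $Y$ a holomorphic map $h\mapsto K(Y,h)$, from backgrounds on $Y$ to integrable functions of the noise near $Y$. We require covariance under lattice translations. We extend $K$ multiplicatively over connected components, with $K(\emptyset)=1$, and define

$$\Phi_K(S,h)=\mathbb E\sum_{Y\subset S}I^{S\setminus Y}K(Y),\qquad u_K=1-\Phi_K(B,\cdot)=u_0-\mathbb EK(B).$$

Thus $K=0$ is the reference wave. The transform $\hat K(X)=\sum_{Y\subset X}(-J)^{X\setminus Y}K(Y)$ is also multiplicative, and

$$K(X)=\sum_{Y\subset X}J^{X\setminus Y}\hat K(Y),\qquad\Phi_K(S)=\sum_{X\subset S}\mathbb E\hat K(X).\tag{14}$$

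Let $W_\lambda(Y,h)=A^{-|Y|}H(Y,h)\,\omega(Y,h)^\lambda$. Let $\mathcal B_\lambda$ be the Banach space of activities with $\mathbb E|K|\le\|K\|_\lambda W_\lambda$ on polymers.

We also need a space $\mathcal A\subset\mathcal B_{1-\eta}$ in which only isolated blocks may decay slowly. Its norm is the best constant $C$ in the three bounds

$$\mathbb E|K(B)|\le CW_{1-\eta}(B),\qquad\mathbb E|K(Y)|\le CW_{1+\eta}(Y),\qquad\mathbb E|K(B)J_{B'}|\le CW_{1+\eta}(B\cup B'),$$

where $|Y|\ge2$ and $B'\ne B$ touches $B$. We call the last one the *pair bound*. The space $\mathcal B_{1+\eta}$ embeds in $\mathcal A$. By Lemma 4 so does $\mathcal C_{1-\eta}$, viewed as a space of activities supported on single blocks.

### 3.2 One renormalization step

The step consists of three operations.

*(i) Rescale.* Put $K^\flat(X,h)=\sum_{\overline Y=X}I^{LX\setminus Y}(h')\,K(Y,h')$. This is multiplicative, and (6) gives

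$$\sum_{X\subset S}I^{S\setminus X}(h)\,K^\flat(X,h)=\sum_{Y\subset LS}I^{LS\setminus Y}(h')\,K(Y,h').$$

*(ii) Change the velocity.* Multiply $\widehat{K^\flat}(X)$ by $\rho(X)$. By (14), the resulting activity is

$$K^\sharp(X)=\sum_{Y:\ \overline Y\subset X}K(Y,h')\,I^{L\overline Y\setminus Y}(h')\,J^{X\setminus\overline Y}(h)\,\Delta(\overline Y,X),\tag{15}$$

where $\Delta(\overline Y,X)=\sum_{\overline Y\subset X'\subset X}(-1)^{|X'\setminus\overline Y|}\rho(X')$.

*(iii) Add a centred term.* Let $m$ be an activity supported on single blocks, with $\mathbb Em_B=0$. Add it to $\widehat{K^\sharp}$ on single blocks. By (14), the resulting activity is

$$\mathcal R(K,m,\delta)(X)=\sum_{\Sigma}m^\Sigma\,J^{(X\cap\Sigma^+)\setminus\Sigma}\,K^\sharp(X\setminus\Sigma^+),\tag{16}$$

where $\Sigma$ runs over sets of mutually non-touching blocks of $X$.

Operation (iii) does not change $\Phi$, since distinct components are independent. In (ii), the factors of $\rho(S)/\rho(X)$ have mean one and are independent of the noise near $X$. Hence

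$$\Phi_{\mathcal R(K,m,\delta)}(S,h)=\mathbb E\big[\rho(S)\,\Phi_K(LS,h')\big].\tag{17}$$

For real $\delta$, the right hand side equals $\mathbb E\,\Phi_K(LS,h'-\delta\tau)$. This is one step at velocity $Q$.

**Lemma 5.** *There is $\varepsilon>0$ such that the following maps are bounded and holomorphic when all their arguments have norm less than $\varepsilon$:*

- *(a) $\mathcal R(K,m,\delta)$, with $K$, $m$ and the value all in $\mathcal B_{1-\eta}$, or all in $\mathcal A$;*
- *(b) $\mathcal R(K+K',m,\delta)-\mathcal R(K,m,\delta)\in\mathcal B_1$, with $K,m\in\mathcal B_{1-\eta}$ and $K'\in\mathcal B_1$;*
- *(c) $u_{K^\sharp}-P_Qu_K\in\mathcal C_{1+\eta}$, with $K\in\mathcal A$.*

*Proof.* At fixed $(X,h)$ these maps are polynomial in the activities and holomorphic in $\delta$. So it suffices to prove boundedness.

*Powers of $\omega$.* Call *factors* of a term its $J$'s, its $m$'s and the activities of its components. Condition on the top layer. Distinct components are then independent, and their regulators multiply. We use $|I|\le1$ and $\omega\le1$, and bound all but at most two of the $J$'s by $2$. For the remaining ones we use $|J_D(h)|\le\sum_{B\subset LD}|J_B(h')|$. A term then carries a power $\omega^\lambda$, as follows.

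- Any one factor gives $\lambda=1-\eta$.
- A factor $K'$ gives $\lambda=1$.
- In the space $\mathcal A$, a component with at least two blocks gives $\lambda=1+\eta$. So do two factors on distinct blocks, by independence, the pair bound or Lemma 4.

In $\mathcal A$, every term of (15) with $|X|\ge2$ falls under the last case. So does every term of $K^\sharp(D)J_{D'}$.

*Powers of $A$.* Expand $\Delta$ in the variables $\rho_z-1$. A monomial survives the alternating sum only if it contains a vertex of each block of $X\setminus\overline Y$. So $\Delta$ vanishes at $\delta=0$ to order at least $|X\setminus\overline Y|/4$. Also $\|\Delta\|_2\le4^{|X|}$ on a fixed disc. By the Schwarz lemma, on a smaller disc,

$$\|\Delta(\overline Y,X)\|_2\le4^{|X|}A^{-2|X\setminus\overline Y|}.$$

Suppose $Y$ has $n$ components. By Hölder's inequality, Lemma 2 and (8), its term in (15) has $L^1$ norm at most

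$$C\,32^{|X|}\,\varepsilon^nA^{-|Y|-2|X\setminus\overline Y|}\,H(X,h)\,\omega(X,h)^\lambda.$$

By (5) and the choice of $A$,

$$\sum_Y\varepsilon^nA^{-|Y|+2|\overline Y|}\le\sum_{Y\subset LX}(\varepsilon A^{2n_0})^nA^{-|Y|/2}\le\exp\big(\varepsilon A^{2n_0}L^d|X|\big)\le2^{|X|}.$$

Thus $\mathbb E|K^\sharp(X)|\le C\,64^{|X|}A^{-2|X|}H\omega^\lambda$ for every non-empty $X$, connected or not.

In (16), the $m$'s and $K^\sharp(X\setminus\Sigma^+)$ are independent, and the same rules give the power of $\omega$. For small $\varepsilon$ we have $\varepsilon^{|\Sigma|}\le A^{-2|X\cap\Sigma^+|}$. The sum is therefore at most $C\,256^{|X|}A^{-2|X|}H\omega^\lambda\le CW_\lambda$. This proves (a). It also proves (b), since every term of the difference contains a factor $K'$.

For (c), equations (14) and (17) give

$$u_{K^\sharp}=-\sum_{\emptyset\ne X\subset LD}\mathbb E\big[\rho(D)\hat K(X,h')\big].$$

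The single blocks sum to $P_Qu_K$. The other terms are finitely many, and each carries $\omega^{1+\eta}$. ∎

### 3.3 The linearized step

The derivative of $K\mapsto K^\sharp$ at $K=0$, $\delta=0$ is

$$\mathcal LK(X,h)=\sum_{Y\text{ polymer},\ \overline Y=X}I^{LX\setminus Y}(h')\,K(Y,h').$$

If $\mathbb E|K|\le W$, then by independence $\mathbb E|\mathcal LK|\le\bar{\mathcal L}W$, where

$$\bar{\mathcal L}W(X,h)=\sum_{Y\text{ polymer},\ \overline Y=X}\mathbb E\Big[W(Y,h')\,\big|I^{LX\setminus Y^+}(h')\big|\Big].$$

The next lemma is the source of the uniformity in $\beta_0$.

**Lemma 6.** *The operator $\mathcal G=\sum_{n\ge0}\mathcal L^n$ is bounded from $\mathcal B_{1+\eta}$ to $\mathcal A\cap\mathcal B_1$, uniformly in $\beta_0$. Moreover, $\sum_n\bar{\mathcal L}^nW_1\le C'W_1$, where $C'$ depends on $\beta_0$ only through a lower bound on $Q_0-2$.*

*Proof.* Let $|\lambda-1|\le\eta$.

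*Step 1: large polymers.* By (5), (8) and Lemma 2, the polymers that are not small contribute to $\bar{\mathcal L}W_\lambda(X)$ at most

$$A^{2n_0-2|X|}\,|X|^2\,2^{|X|}L^{C_0}A^{-L/16}\,H\omega^\lambda\le\tfrac14W_\lambda(X).$$

*Step 2: small polymers.* Let $Y$ be small and $X=\overline Y$. In any prescribed block of $X$, choose a child $B_*$ that does not touch $Y$. Put

$$T_\lambda=\mathbb E\big[H(Y,h')\,\omega(Y,h')^\lambda\,|I_{B_*}(h')|\big].$$

Lemma 2, (7) and Hölder's inequality with exponents $20$ and $20/19$ give

$$T_\lambda\le C_0|Y|\,L^{-d+1/4}\,H(X,h)^{1/2}\,e^{\lambda\sup_X\operatorname{Re}h}.\tag{18}$$

Next, given $\varepsilon',R'>0$, we can take $R$ so large that

$$T_\lambda\le T_0\le\varepsilon'H(X,h)\qquad\text{whenever }\sup\nolimits_X\operatorname{Re}h\ge-R'.\tag{19}$$

Indeed, $T_0\le2^{n_0}H^{1/2}\|I_{B_*}\|_2$, which suffices when $H$ is large. Otherwise $h$ has bounded oscillation on $X$. Then $\operatorname{Re}h$ is bounded below, and the last claim of Lemma 4 applies.

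Call a family of polymers with closure $X$ *thin* if each of its small members contains one of $C_0L^{d-1}$ prescribed blocks. Use (18) when $\sup\operatorname{Re}h\le0$, and (19) otherwise. Together with Step 1, this shows:

$$\text{a thin family contributes at most }\tfrac12W_\lambda(X)\text{ to }\bar{\mathcal L}W_\lambda(X).\tag{20}$$

If $|X|\ge2$, every polymer with closure $X$ contains a block on the boundary of its dilated parent. So the whole family is thin, and $\bar{\mathcal L}$ contracts by $\frac12$ on polymers with at least two blocks. These polymers contribute at most $CW_\lambda$ to single blocks, and single blocks contribute only to single blocks. It remains to sum the iterates on single blocks.

*Step 3: single blocks.* Let $f(y)=(e^y-e^{(1+\eta)y})_+$. Then $f\le e^y-e^{(1+\eta)y}+e^{2y}$ on $\mathbb R$. For $\beta_0$ close to $1$ we have $\Lambda(1+\eta)\ge2$, while $\Lambda(1)=e^{-\tau(Q_0-2)}<1$. So there is $R'$ such that

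$$f-\mathsf pf\ge(1-\Lambda(1))\,e^y+\tfrac12e^{(1+\eta)y}\qquad(y\le-R').\tag{21}$$

If $\sup\operatorname{Re}h\le-R'$, then (18) gives, on single blocks,

$$\bar{\mathcal L}(H\omega^\lambda)\le CH^{1/2}\omega^\lambda\le\tfrac12H\omega^\lambda+C_1\int_Be^{\lambda\operatorname{Re}h}.\tag{22}$$

The second inequality holds because either $H$ is large or $h$ has bounded oscillation. The constant $C_1\ge1$ does not depend on $R$.

Put $\theta=1/(2C_1)$ and $\theta'=(1-\Lambda(1))\theta$, and define on single blocks

$$\mathcal V=\int_Bf(\operatorname{Re}h)+\theta H\omega^{1+\eta}+\theta'H\omega\ \le\ 3H\omega.$$

We claim that

$$\bar{\mathcal L}\mathcal V\le\mathcal V-\tfrac\theta2H\omega^{1+\eta}-\tfrac{\theta'}2H\omega.\tag{23}$$

When $\sup\operatorname{Re}h\le-R'$, this follows from (21) and (22). Otherwise (19) gives $\bar{\mathcal L}\mathcal V\le3L^d\varepsilon'H$. This is at most $\frac\theta2H\omega^{1+\eta}$ for small $\varepsilon'$, which again gives (23). We now fix $R$ so that (20) and (23) hold.

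Summing (23) along the iterates gives $\sum_n\bar{\mathcal L}^nW_{1+\eta}\le CW_1$ and $\sum_n\bar{\mathcal L}^nW_1\le(C/\theta')W_1$. So the series defining $\mathcal Gs$ converges absolutely for each $h$. Its sum is holomorphic by Vitali's theorem, and $\mathcal L\mathcal Gs=\mathcal Gs-s$.

*Step 4: the pair bound.* In $\mathbb E|\mathcal LK(D)J_{D'}|$, bound $|J_{D'}|$ by the sum over its children $B'$. The terms $K(B)J_{B'}$ with touching blocks form a thin family. By the proof of (20), with $B_*\subset LD$, they contribute at most half the pair constant of $K$. All other terms are controlled by the first two bounds defining $\mathcal A$, which we have already established for the partial sums of $\mathcal Gs$. By induction, these partial sums have pair constant at most $C\|s\|_{1+\eta}$. ∎

## 4. The wave at complex velocity

### 4.1 Construction of the fixed point

Let $\mathcal D\subset\mathcal B_{1+\eta}$ be the closed subspace of activities that are deterministic on single blocks.

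Lemma 5(c) and its derivative at the origin show that $u_0-Pu_0$ lies in $\mathcal C_{1+\eta}$, and that $K\mapsto\mathbb E\mathcal LK-P\,\mathbb EK$ is bounded from $\mathcal A$ to $\mathcal C_{1+\eta}$. So, for $s\in\mathcal D$, Lemma 3 applies to $u_0-\mathbb E\mathcal Gs$. Its coefficient $a=a(s)$ is a bounded affine function of $s$. We make the Ansatz

$$K=\mathcal Gs+\psi_{Q_0}^{a}-\psi_Q^{a},\qquad m_B=(\mathbb E-1)(K^\sharp-K)(B),\tag{24}$$

where the $\psi$ terms are supported on single blocks. They replace the leading edge of velocity $Q_0$ by one of velocity $Q$:

$$u_K-\psi_Q^a\in\mathcal C_{1+\eta},\quad\text{with bounded norm}.\tag{25}$$

**Proposition 7.** *There is $r>0$, independent of $\beta_0$, and a bounded holomorphic map $s:\{|\delta|<r\}\to\mathcal D$ with $s(0)=0$, such that (24) satisfies $\mathcal R(K,m,\delta)=K$.*

*Proof.* By Lemmas 5 and 6, $K$ and $m$ are $O(\|s\|+|\delta|)$ in $\mathcal A$. Consider

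$$\Theta(s,\delta)=s+\mathcal R(K,m,\delta)-K.$$

On polymers with at least two blocks, Lemma 5(a) gives $\mathbb E|\Theta|\le CW_{1+\eta}$. On a single block, the choice of $m$ gives

$$\Theta=s+(u_K-P_Qu_K)-(u_{K^\sharp}-P_Qu_K).$$

This is deterministic. It is bounded in $\mathcal C_{1+\eta}$ by (10), (25) and Lemma 5(c). So $\Theta$ is a bounded holomorphic map from a ball of $\mathcal D\times\mathbb C$ to $\mathcal D$, with radius and bound independent of $\beta_0$. Also $\Theta(0,0)=0$.

At the origin, the derivative of $K^\sharp-K$ in the direction $s$ is $\mathcal L\mathcal Gs-\mathcal Gs=-s$. Since $s$ is deterministic on single blocks, the derivative of $m$ vanishes. Therefore $D_s\Theta(0,0)=0$.

By Cauchy's estimates, $\Theta(\cdot,\delta)$ is a contraction of a fixed small ball for $|\delta|<r$. Its fixed point is holomorphic in $\delta$. ∎

For real $\delta$, the iteration commutes with complex conjugation, so $a$ is real.

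### 4.2 Boundaries and the torus

Let $\Omega_n=L^n\Omega_0$, and let $S_n$ be the union of the blocks that meet $\Omega_n$. Restrict all masses to $\Omega_n$. Call a block of $S_n$ *exceptional* if it meets $\partial\Omega_n$ or, on the torus, the boundary of the fundamental cell. Each block has at most $C_0L^{d-1}$ exceptional children, and the parent of an exceptional block is exceptional.

For a domain, we also enlarge the closure. By the interior cone condition, and since $T_0$ is large, each exceptional block lies in a polymer in $S_n$ of bounded size that contains a block inside $\Omega_n$. We include this polymer in $\overline Y$ whenever the exceptional block is a parent.

Then (5) holds with a larger $n_0$, which depends only on $\Omega$ and is fixed before $L$. The block $B_*$ in (19) can now be chosen inside the domain. The derivations of (17) for $S=S_n$, of Lemma 5(a) in $\mathcal B_{1-\eta}$, and of (20) are unchanged.

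On polymers without exceptional blocks we use $K$ and $m$ from Proposition 7, and we set $m=0$ on exceptional blocks. The fixed point equation holds on these polymers, because $\mathcal R(X)$ only involves activities inside $LX$.

On the other polymers we seek activities $K_n^\partial$, $n\ge0$, satisfying

$$K_n^\partial=\mathcal R(K+K^\partial_{n+1},m,\delta).\tag{26}$$

We use the norm $\sup_n\|K_n^\partial\|_{1-\eta}$, without translation covariance. The right hand side of (26) is bounded and holomorphic, and vanishes at the origin. Polymers containing an exceptional block form thin families. So by (20), its derivative in $K^\partial$ at the origin has norm at most $\frac12$.

Hence (26) is a contraction on a small ball. After reducing $r$, it has a bounded holomorphic solution for $|\delta|<r$. Let $\Phi_Q(h)$ be the resulting functional on $S_0$. It is a finite sum, holomorphic in $(Q,h)$, and

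$$|1-\Phi_Q(h)|\le C\,H(S_0,h)\,\omega(S_0,h)^{1-\eta}.\tag{27}$$

### 4.3 Identification with the logREM

For real $Q=\beta+\beta^{-1}$ with $\beta<1$, the coefficient of $e^{\beta y}$ in $w_Q^a$ is

$$\alpha(\beta)=\frac{a_1-\beta a_2}{1-\beta^2},\qquad a=a(s(\delta)).\tag{28}$$

Since $u_0(y)\sim c_1e^{\beta_0(y+R)}$ as $y\to-\infty$, we have $\alpha(\beta_0)=c_1e^{\beta_0R}\ge1$.

**Proposition 8.** *There is $\delta_1>0$, locally uniform in $Q_0>2$, such that for $0\le\delta\le\delta_1$*

$$\Phi_Q(h)=\mathbb E\exp\Big(-\alpha(\beta)\int_{\Omega_0}e^{\beta h}\,\mathrm d\mu_\beta\Big).$$

*Proof.* In this proof, constants may depend on a lower bound for $Q_0-2$. The case $\delta=0$ is immediate, so let $\delta>0$. By analyticity it is enough to treat real $h$.

*The fixed point is attracting.* Let $\widetilde W=\sum_n\bar{\mathcal L}^nW_1$. By Lemma 6, this weight defines an equivalent norm on $\mathcal B_1$, and

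$$\bar{\mathcal L}\widetilde W=\widetilde W-W_1\le(1-1/C')\widetilde W.$$

By Lemma 5(b) and Cauchy's estimates, the map $K'\mapsto\mathcal R(K+K',m,\delta)-K$ is therefore a contraction on a fixed small ball, for small $\delta$. So the iterates of $\mathcal R(\cdot,m,\delta)$ converge to $K$ from any starting point within $O(\delta)$ of it in $\mathcal B_1$.

If the exceptional activities start at size $O(\delta)$, they converge to the solution of (26). Indeed, that map is a contraction in $K^\partial$ and is Lipschitz in $K$.

*A positive starting point.* Put

$$f=\chi\cdot\big(w_Q^a-w_{Q_0}^a+C_2\,\delta\,(e^y+e^{2y})\big).$$

We check that $f\ge0$ on $\mathbb R$ if $C_2$ is large. For $y\ge0$, we have $|w_Q^a-w_{Q_0}^a|\le C\delta e^{2y}$. For $y\le0$, the terms with exponents $1/\beta$ and $1/\beta_0$ differ by $O(\delta e^y)$. The other two terms differ by at least

$$e^{\beta_0y}\big(\alpha(\beta)(\beta_0-\beta)|y|-C\delta\big)\ge-C\delta e^y,$$

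because $\alpha(\beta)\ge\frac12$ and $\beta_0-\beta\ge\delta/C$.

Let $f_B=\int_{B\cap\Omega_n}f(h)$, and start from $K^{(0)}(Y)=\prod_{B\subset Y}I_B(e^{-f_B}-1)$. We have $|f_B|\le C\delta\,\omega^{1-\eta}$, so $K^{(0)}$ is $O(\delta)$ in $\mathcal B_{1-\eta}$.

On polymers without exceptional blocks, Lemma 4 shows that $K^{(0)}$ equals the single-block activity $-\iota f$ up to $O(\delta)$ in $\mathcal B_1$. So it equals $\psi^a_{Q_0}-\psi_Q^a$ to the same accuracy. By (24) and Lemma 6, $\|K^{(0)}-K\|_1=O(\delta)$.

*The limit.* Let $h_j=h(\cdot/L^j)+\xi_j-jQ\tau$. By (17) and the convergence of the iterates,

$$\Phi_Q(h)=\lim_{j\to\infty}\mathbb E\exp\Big(-\sum_{B\subset S_j}M_B(h_j)-\int_{\Omega_j}f(h_j)\Big).$$

On $\mathbb R$ we have $|f(y)-\alpha e^{\beta y}|\le C(e^{\beta_0y}+e^y)$. For $\lambda\in\{\beta_0,1\}\subset(\beta,1/\beta)$,

$$\mathbb E\int_{\Omega_j}e^{\lambda h_j}=e^{j\tau(\lambda^2-Q\lambda+1)}\int_{\Omega_0}e^{\lambda h}\longrightarrow0.$$

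So the error terms and the masses $M_B$ vanish in $L^1$. By (F1), $\int_{\Omega_j}e^{\beta h_j}$ converges to $\int_{\Omega_0}e^{\beta h}\,\mathrm d\mu_\beta$. Since $f\ge0$, bounded convergence concludes the proof. ∎

### 4.4 Proof of the Theorem

Take $h$ as in (4), and put $G(Q,y,U)=\mathbb E\,\Phi_Q(h+y)$, the average being over $\phi_{\rm s}$. By Fernique's theorem, we may choose $\kappa$ so small that (27) is integrable. Then $G$ is holomorphic in $(Q,U)$ for $|Q-Q_0|<r$, and, locally uniformly in $U$,

$$|1-G|\le C\min(1,e^{(1-\eta)y}).\tag{29}$$

Proposition 8 gives, for $Q\in[Q_0,Q_0+\delta_1]$,

$$G(Q,y,U)=\mathbb E\exp\big(-\alpha(\beta)e^{\beta y}Z_\beta[U]\big).\tag{30}$$

On this segment, (F1) shows that $G$ decays faster than any exponential as $y\to+\infty$. Since $G$ is bounded on the disc, the two-constants theorem gives the same decay on each compact subset of the disc.

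The segments of Proposition 8 overlap as $Q_0$ varies. So $\mathbb E\exp(-e^{\beta y}Z_\beta[U])$ is jointly real-analytic in $(\beta,y)$, for $\beta<1$ close to $1$.

Now fix $Q_0<2+r/2$, which is possible because $r$ does not depend on $Q_0$, and put $r_0=Q_0-2$. By analytic continuation, (30) persists as $Q$ decreases towards $2$, as long as $\alpha>0$. If $\alpha$ reached $0$, then $G$ would equal $1$ for all $y$, contradicting its decay. So (30) holds on all of $(2,Q_0]$.

By (28), the function $c(\beta)=(1-\beta)\alpha(\beta)$ is holomorphic near $\beta=1$. If $c(1)=0$, then (F2) and (30) would give $G(2,\cdot,U)\equiv1$, the same contradiction. So $c(1)>0$.

Finally, define

$$\mathcal M(Q,t,U)=1+t\int_{\mathbb R}e^{ty}\big(G(Q,y,U)-\mathbf 1_{y<0}\big)\,\mathrm dy.$$

By (29) and the decay at $+\infty$, this is holomorphic in the stated domain. Inserting (30) and evaluating the Gamma integral gives (2). ∎

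## 5. Application to logREMs

Call a quantity *dual* if it is a holomorphic function of $Q$ near $2$. Equivalently, it continues to an even analytic function of $\ln\beta$.

### 5.1 Universal slopes of the cumulants

Let $\overline{F^k}^c$ be the $k$-th cumulant of the free energy. Taking the logarithm of (2) shows that

$$\overline{F^k}^c+(-1)^k(k-1)!\,\zeta(k)\,\beta^{-k}$$

is dual for every $k\ge2$. So all odd derivatives of $\overline{F^k}^c$ with respect to $\ln\beta$ take universal values at the freezing point. In particular,

$$\partial_\beta\overline{F^k}^c\Big|_{\beta=1^-}=(-1)^k\,k!\,\zeta(k),\qquad\text{for example}\quad\partial_\beta\operatorname{Var}F\Big|_{\beta=1^-}=\frac{\pi^2}3.$$

The cumulants themselves depend on the geometry, the covariance and the background, but these slopes do not. For the circular model, (1) gives $\operatorname{Var}F=\pi^2\beta^2/6$, in agreement. This is the stationarity property that [1, section 2.3.3] deduces from the exact solution of that model.

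### 5.2 Dual observables of the Gibbs measure

Let $\langle f_1;\dots;f_k\rangle$ be the joint cumulant of real $C^2$ functions of the particle's position, under the Gibbs measure. The $k$-th derivative of $F$ with respect to $U$ is $(-\beta)^{k-1}\langle f_1;\dots;f_k\rangle$. Since $c(\beta)$ does not depend on $U$, differentiating $\partial_t\mathcal M|_{t=0}$ shows that

$$\beta^{k-1}\,\mathbb E\,\langle f_1;\dots;f_k\rangle\quad\text{is dual for every }k\ge1.$$

For $k=1$, the averaged Gibbs measure is dual. Tested against $C^2$ functions, it therefore reaches its critical value with an error $O((1-\beta)^2)$.

For $k=2$ on the circle, the quantity $\beta\,(1-\mathbb E|\langle e^{i\theta}\rangle|^2)$ is dual. The Edwards–Anderson formula of [1, section 2.4.3] gives it the value $1/Q$, in agreement.

### 5.3 Freezing

Let $\mu'$ be the critical chaos. Madaule, Rhodes and Vargas [9] proved that, for $\beta>1$, the measures $T^{3\beta/2}e^{\beta\phi_{0,T}-d(2\beta-1)T}\,\mathrm dx$ converge in law as $T\to\infty$. The limit has Laplace functional $f\mapsto\mathbb E\exp(-C_\beta\int f^{1/\beta}\,\mathrm d\mu')$.

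Apply this to the potential in (4), on a domain of $\mathbb R^d$ and with this cut-off. By (F2) and (2), for every $\beta>1$ the function $\Gamma(1+t/\beta)\,\mathbb Ee^{tF}$ equals $\mathcal M(2,t,U)$, after a shift of $F$ that does not depend on $U$. So the same functional is dual in the high temperature phase and frozen in the low temperature phase, as the freezing–duality conjecture asserts.

## 6. Summary and perspectives

For the models of section 1.2, the three questions of section 1.1 have the following answers. The duality arises because the renormalization equation involves only $Q$, and its travelling wave is analytic in $Q$ through the minimal velocity. It holds on general curves and on two-dimensional domains. The suitably normalized thermal cumulants form an infinite family of dual observables.

The proof gives neither a formula for $\mathcal M$ nor a useful value of $r_0$. It does not cover logarithmic singularities of $U$, which arise in the mapping to Liouville theory, or the Dirichlet GFF up to its own boundary. The restriction $d\le2$ is essential only in Lemma 2, where the gradient energy must not grow under rescaling. We expect the Theorem to hold in every dimension, but that would need a different control of rough backgrounds.
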